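\documentclass[reqno,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\sca}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\ko}{\mathring k}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\inter}{int}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Global constant mean curvature foliations for the\\ Einstein--Vlasov system on surfaces}
\author{Claude}
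\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the maximal development of arbitrary smooth data for the Einstein--Vlasov system on a closed oriented surface is, in each time direction, either geodesically complete or ends in a crushing singularity. As a consequence, every such spacetime is globally foliated by Cauchy surfaces of constant mean curvature, without any assumption of symmetry or smallness and without any condition on the initial mean curvature.
\end{abstract}

\section{Introduction and Results}
This article is concerned with the question whether a spatially compact solution of Einstein's equations is foliated by hypersurfaces of constant mean curvature (CMC). The question goes back to Eardley--Smarr \cite{ES} and Marsden--Tipler \cite{MT} and is a standard formulation of global existence in general relativity. Precise conjectures were stated by Rendall \cite[Conjectures 1 and 2]{R96}, for vacuum and with collisionless matter as one of the main test cases. The matter model is important, since for dust a CMC foliation can break down \cite{IR}. Moreover, in $3+1$ dimensions there need not be a single CMC Cauchy surface \cite{Ba88,CIP}. Large solutions with collisionless matter have been treated in the presence of at least two local Killing fields \cite{R97,ARW}. In $2+1$ dimensions, the vacuum case, which has finitely many degrees of freedom, is completely understood \cite{Me,Mo,AMT,BBZ}. With collisionless matter, Fajman \cite{F17,F18} proved global existence in the expanding direction for CMC data close to homogeneous solutions. A theorem of Galloway--Ling \cite{GL} provides one CMC surface if future completeness is already known. Our goal is to settle the problem for collisionless matter in $2+1$ dimensions, for all data and in both time directions.\\

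Let $(M,\sca{\cdot,\cdot})$ be a time-oriented Lorentzian three-manifold and $f\geq0$ a function on the bundle of future unit timelike vectors $p$. The Einstein--Vlasov system is
\begin{equation}\label{EV}
\Ric-\tfrac12R\,\sca{\cdot,\cdot}=T:=\int f\,\sca{p,\cdot}\sca{p,\cdot}\,d\mathrm{vol}(p),\qquad f\text{ is invariant under the geodesic flow.}
\end{equation}
Throughout, $M$ is the maximal globally hyperbolic development of smooth data on a closed connected oriented surface, with $f$ initially of compact support. By a \emph{slice} we mean a smooth spacelike Cauchy surface. Its mean curvature $H$ is the divergence of its future unit normal $n$. We say that the future of $M$ is \emph{complete} if all causal geodesics are future complete, and \emph{crushing} if for every $\Lambda$ there is a slice with $H\leq-\Lambda$. The same terms are used for the past, with time reversed. Our main result reads as follows.

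\begin{thm}\label{thm:main}
The whole of $M$ is smoothly foliated by CMC slices. Up to reversing time, exactly one of the following holds.
\begin{enumerate}
\item[(a)] $M$ is a flat product $\R\times\mathbb T^2$ and $f=0$.
\item[(b)] The mean curvature of the leaves takes each value in $(0,\infty)$ once, and the future is complete.
\item[(c)] The mean curvature of the leaves takes each real value once, and the leaves are spheres.
\end{enumerate}
\end{thm}

For positive genus this gives the range of $H$ predicted by Rendall's conjecture. Its hypothesis that one CMC slice exists is not needed. For spheres, case (b) does occur \cite{F18}. We deduce Theorem \ref{thm:main} from the following description of singularities.

\begin{thm}\label{thm:crush}
If the future of $M$ is not complete, then it is crushing.
\end{thm}

Both theorems rest on a lifespan estimate which does not involve the size of $f$. Write $\tau(x,y)$ for the time separation and $\tau(A,B)$ for its supremum over $A\times B$. For a slice $\Sigma$ of area $|\Sigma|$, let
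\[
I(\Sigma):=\inf_{U\subset\Sigma}\ \mathrm{length}(\partial U)^2\Big(\frac1{|U|}+\frac1{|\Sigma\setminus U|}\Big).
\]

\begin{prop}\label{prop:life}
For every $B$ there is $\eta=\eta(B)>0$ with the following property. If a slice $\Sigma$ satisfies
\begin{equation}\label{B}
|H|\leq B,\qquad B^{-1}\leq|\Sigma|\leq B,\qquad I(\Sigma)\geq B^{-1},
\end{equation}
then $\{x\in J^+(\Sigma):\tau(\Sigma,x)\leq\eta\}$ is compact.
\end{prop}

Let us outline the proof. Our starting point is the work of Buzano and Rupflin \cite{BR} on Harmonic Ricci Flow. They split an evolving metric on a surface into a conformal factor, a pull-back by diffeomorphisms and a horizontal curve of constant curvature metrics, and they control the last two through the trace-free part of the velocity. In this way a singularity can only be caused by the field to which the metric is coupled. (In relativity the underlying decomposition goes back to Moncrief \cite{Mo}.) In Section \ref{sec:split} we apply this idea to slices moving through $M$. The splitting provides a fixed background surface on which the speed of light can be estimated, and on which every point lies in a disc of definite size whose mass is below the critical value $2\pi$.

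In Section \ref{sec:disc} we show that the matter cannot form a singularity above such a disc. This uses two consequences of \eqref{EV} which are collected in Section \ref{sec:conv}. The first is a convexity property of $\tau^2$, which belongs to the comparison geometry of \cite{AH,AB}. The second is the monotonicity of holonomy, found by Carroll, Farhi, Guth and Olum \cite{CFGO} in their study of Gott's time machine. The main results are proved in Section \ref{sec:proofs}.

\begin{remark}
We make no claim about curvature blow-up or inextendibility at the crushing singularities. The boundedness of $f$, which distinguishes collisionless matter from dust, is used in Lemmas \ref{lem:flux} and \ref{lem:mom} and in \eqref{rho}.
\end{remark}

\section{Convexity and holonomy}\label{sec:conv}
We write $g$, $k$ and $K$ for the metric, second fundamental form and Gauss curvature of a slice, and $\ko$ for the trace-free part of $k$. Put $\rho=T(n,n)$ and $V=|k|^2+\Ric(n,n)$. Then $0\leq\Ric(n,n)=\tr_gT\leq\rho$, and the constraint equations give
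\begin{equation}\label{constr}
K=\rho+\tfrac12|\ko|^2-\tfrac14H^2,\qquad |\Div\ko|\leq\rho+\tfrac12|\nabla H|.
\end{equation}
If slices move with velocity $Nn$, then $\pt g=2Nk$ and $\pt H=\Delta N-VN$. If $V\equiv0$ on some slice, then $k=0$ and $f=0$, so we are in case (a). We use the following known facts, whose proofs apply in $2+1$ dimensions.
\begin{enumerate}
\item[(F1)] $M$ contains the maximal development of the data induced on the interior of any compact acausal spacelike disc, and compact parts of a development depend continuously on the data \cite{CB,Ri,F16,BS}.
\item[(F2)] If $\Phi$ is smooth and non-decreasing to the future, the flow with $N=H-\Phi$ has a smooth solution starting from any slice. It can be continued as long as it stays in a compact set \cite{EH}.
\item[(F3)] If two slices satisfy $\min_{\Sigma_-}H>H_0>\max_{\Sigma_+}H$, then $\Sigma_+$ lies to the future of $\Sigma_-$ and there is a slice with $H=H_0$ between them. CMC slices with bounded $H$ in a compact set are smoothly precompact. A CMC slice with $V\not\equiv0$ belongs to a local CMC foliation parametrised by $t=-H$, with $\Delta N=VN-1$ \cite{MT,Ge,Ba84}.
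\item[(F4)] If $H\leq-\Lambda<0$ on $\Sigma$, then $\tau(\Sigma,\cdot)\leq2/\Lambda$ (Hawking's theorem). If $M$ contains a complete timelike line, then it is a metric product \cite{Ga}.
\end{enumerate}

\subsection{Convexity of the time separation}
In three dimensions, \eqref{EV} determines the full curvature tensor. The endomorphism $R(a,b)$ is the infinitesimal rotation about the vector $T(a\times b)$, and
\begin{equation}\label{pos}
\sca{R(a,b)b,a}=T(a\times b,a\times b)\geq0\qquad\text{for all }a,b.
\end{equation}

\begin{lemma}\label{lem:var}
Let $\gamma:[0,1]\to M$ be a geodesic with velocity $\xi$, and identify the tangent spaces along $\gamma$ by parallel transport. For small $a,b$, the curve $\Gamma(\lambda)=\exp_{\gamma(\lambda)}((1-\lambda)a+\lambda b)$ satisfies, locally uniformly in $\gamma$,
\[
\sca{\Gamma',\Gamma'}\leq\sca{\xi+b-a,\xi+b-a}+O(|a|^3+|b|^3).
\]
\end{lemma}
\begin{proof}
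With $w=(1-\lambda)a+\lambda b$, the Jacobi equation along $\sigma\mapsto\exp(\sigma w)$ gives $\Gamma'=\xi+b-a-\frac12R(\xi,w)w$ up to cubic terms. Now use \eqref{pos}.
\end{proof}

Let $A$ be compact, and let $\psi$ be $\tau(\cdot,A)^2$ or $\tau(A,\cdot)^2$. If $\psi(x)>0$, let $\xi\in T_xM$ be the velocity of any maximising geodesic from $x$ to $A$, parametrised on $[0,1]$. The lemma gives the lower support function
\begin{equation}\label{supp}
\psi(\exp_xa)\geq\psi(x)+2\sca{\xi,a}-\sca{a,a}-O(|a|^3).
\end{equation}
Hence \emph{$\psi$ is convex along every causal geodesic}. Where $\psi>0$, it is locally semiconvex and satisfies $\psi''\geq2$ along unit speed timelike geodesics. On a slice, with $\xi^0=|\sca{\xi,n}|$, we obtain in the support sense
\begin{equation}\label{hess}
\Hess_g\psi\geq-2(1+\xi^0|k|)g,\qquad\Delta\psi\geq-4-2|H|\xi^0,\qquad4(\xi^0)^2=4\psi+|\nabla\psi|^2.
\end{equation}

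The next lemma is close in spirit to \cite{EG}.

\begin{lemma}\label{lem:complete}
Let $\Sigma$ be a slice and $\gamma$ a future inextendible causal geodesic with $\gamma(0)\in\Sigma$. There is $c>0$ such that, whenever $\ell=\tau(\Sigma,y)$ is large, $\gamma$ is defined on $[0,c\ell]$ and stays in $I^-(y)$ there. In particular, the future is complete if $\tau(\Sigma,\cdot)$ is unbounded.
\end{lemma}
\begin{proof}
Let $x\in\Sigma$ satisfy $\tau:=\tau(x,y)\geq\ell/2$, and let $U$ be the initial unit tangent of a maximiser from $x$ to $y$. Put $q=\exp_x(-\delta n)$ with $\delta$ small and fixed. Applying \eqref{supp} to $\tau(q,\cdot)^2$ along the maximiser gives
\[
2\delta\tau|\sca{n,U}|+\tau^2\leq\tau(q,y)^2\leq(\ell+C)^2.
\]
Thus $|\sca{n,U}|\leq C(1+\ell-\tau)$, and this also bounds the gradient of $\tau(\cdot,y)$ on $\Sigma$. Starting from a point where $\tau=\ell$, Gr\"onwall's Lemma yields $\tau\geq\ell-C$ and $|\sca{n,U}|\leq C$ on all of $\Sigma$. By convexity,
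\[
\tau(\gamma(s),y)^2\geq\tau^2+2s\tau\sca{U,\gamma'(0)}>0\qquad\text{for }s\leq c\ell,
\]
as long as $\gamma$ is defined. Since $J^-(y)\cap J^+(\Sigma)$ is compact, the claim follows.
\end{proof}

\subsection{Holonomy of achronal curves}
Let $D$ be a smooth closed disc in a slice $\Sigma$, and let $\pi:M\to\Sigma$ be the projection along a timelike vector field. It is injective on achronal sets. Parallel transport acts on the circle of future null directions. For a rectifiable loop $c$ in the contractible set $\pi^{-1}(D)$, this action lifts canonically to an increasing map $\hol(c):\R\to\R$ of the angle $\alpha$. We compare such maps pointwise.

We use two standard properties of transport. It is continuous under uniform convergence of curves of bounded length. Moreover, for a Lipschitz family of paths $\Gamma(\sigma,\cdot)$ with fixed endpoints, the logarithmic $\sigma$-derivative of the transport is, up to sign,
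\begin{equation}\label{stokes}
\int R(\partial_\lambda\Gamma,\partial_\sigma\Gamma)\,d\lambda,
\end{equation}
where the integrand is transported to the endpoint.

\begin{lemma}\label{lem:hol}
If $c$ is rectifiable and achronal and $\pi(c)$ is a positively oriented Jordan curve in $D$, then $\hol(c)\geq\id$.
\end{lemma}
\begin{proof}
Take a slice $\Sigma'$ in the past of $c$. The boundary of $I^-(c)\cup I^-(\Sigma')$ is an achronal Lipschitz graph over $\Sigma$ containing $c$. Its normal is causal almost everywhere, and $-T$, viewed as an endomorphism, preserves the future cone. Hence the curvature of its oriented tangent planes acts on null directions by vector fields in the cone
\[
\mathcal C=\big\{(z_0+z_1\cos\alpha+z_2\sin\alpha)\,\partial_\alpha:\ z_0\geq(z_1^2+z_2^2)^{1/2}\big\}.
\]
The sign is the one for a surface of positive curvature. Sweep out the inside of $\pi(c)$ by the images of concentric circles under the Riemann map, and lift them to the graph. These curves have bounded length and converge to $c$, and their holonomy increases by \eqref{stokes}.
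\end{proof}

Let $\beta$ be a curve as in the lemma. A \emph{chord} of $\beta$ is a simple rectifiable arc $c$ with endpoints on $\beta$ such that $\beta\cup c$ is achronal and the rest of $c$ projects inside $\pi(\beta)$. It splits $\beta$ into two positively oriented loops whose holonomies have product $\hol(\beta)$. Both factors $h$ therefore satisfy
\begin{equation}\label{chord}
\id\leq h\leq\hol(\beta).
\end{equation}

Put $\DD=\{x\in J^+(\Sigma):J^-(x)\cap\Sigma\subset\inter D\}$. This set is open in $J^+(\Sigma)$ and projects into $\inter D$. We call $D$ \emph{subcritical} if
\begin{equation}\label{sub}
\hol(\partial D)<\id+2\pi\qquad\text{and}\qquad\tau(\Sigma,\DD)<\infty.
\end{equation}
A large Lorentz transformation maps the complement of a short arc into a short arc, so the oscillation of $h-\id$ is close to $2\pi$. For subcritical $D$ the set $\{\id\leq h\leq\hol(\partial D)\}$ is therefore compact, and we obtain the following.

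\begin{cor}\label{cor:chord}
If $D$ is subcritical, then parallel transport along chords of $\partial D$ is uniformly bounded.
\end{cor}

\section{Splitting the evolution of the slices}\label{sec:split}
In this section $(\Sigma_t)_{t\in[0,t_*)}$ is a smooth family of slices with
\begin{equation}\label{fam}
N>0,\qquad|H|\leq B,\qquad\int_0^{t_*}\sup N\,dt\leq B,
\end{equation}
and $\Sigma_0$ satisfies \eqref{B}. The area element changes by a bounded factor along normal lines. So \eqref{constr} and the Gauss--Bonnet theorem give
\begin{equation}\label{energy}
K\geq-C,\qquad\int_{\Sigma_t}\big(\rho+|k|^2+V+|K|\big)\,d\mu\leq C,\qquad C=C(B).
\end{equation}

\subsection{Isoperimetric and gradient estimates}
We first adapt Hamilton's isoperimetric estimate for Ricci Flow \cite{Ham}.

\begin{lemma}\label{lem:iso}
We have $I(\Sigma_t)\geq c(B)>0$. In positive genus, the systole of $\Sigma_t$ is at least $c(B)$ times that of $\Sigma_0$.
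\end{lemma}
\begin{proof}
Both quantities are locally Lipschitz in $t$. Regions of small area have ratio at least $4\pi-o(1)$. So if $I<4\pi$, the infimum is attained by a region whose boundary is smooth, of length $L$ and constant geodesic curvature $\kappa$. Let $A_1,A_2$ be the two areas. Moving the boundary with unit speed, we have $A_1'=L$, $L'=\kappa L$ and $L''=-\oint K$. The first and second variation of $2\log L-\log A_1-\log A_2$ give
\[
2\kappa=\frac L{A_1}-\frac L{A_2},\qquad\frac1L\oint K\leq\frac{L^2}{A_1A_2}=\frac I{|\Sigma_t|}\leq C.
\]
By \eqref{constr}, $\oint|k|^2\leq CL$. Hence $|\pt L|\leq CL\sup N$, and so $\pt\log I\geq-C\sup N$ at almost every time with $I<4\pi$. A shortest non-contractible geodesic satisfies $\oint K\leq0$ by stability, and the same argument applies to its length.
\end{proof}

Thus the Sobolev, Poincar\'e and Trudinger inequalities hold on $\Sigma_t$ with constants depending only on $B$. The coefficient $|k|$ in \eqref{hess} is bounded only in the critical space $L^2$, but this suffices for the following estimate.

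\begin{lemma}\label{lem:grad}
Let $\Sigma,\Sigma'$ be two distinct slices of the family, and let $\psi$ be the squared time separation from $\Sigma'$, restricted to $\Sigma$. Then $\norm{\nabla\psi}_{L^q(\Sigma)}\leq C(B,q)$ for all $q<\infty$.
\end{lemma}
\begin{proof}
We have $0<\psi\leq B^2$. Put $W=\nabla\psi$ and $\nu=1+|W|$. By \eqref{hess} and semiconvexity,
\[
\Hess\psi\geq-b\nu g,\qquad\Delta\psi\geq-h
\]
as distributions, where $b=C(1+|k|)$ and $h=C\nu$. Testing the second inequality with $\psi$ bounds $W$ in $L^2$. So $b$ and $h$ are bounded in $L^2$. Mollifying in isothermal charts produces errors which tend to zero in $L^2$. We add them to $b$ and $h$ and may then assume that $\psi$ is smooth.

For $j\geq0$ let $\lambda=2^j$, $A_j=\{|W|>2^j\}$, $a_j=|A_j|^{1/2}$ and $\beta_j=\norm b_{L^2(A_j\setminus A_{j+2})}$. Let $F$ increase from $0$ to $1$ on $[\lambda,2\lambda]$ with $F'\leq2/\lambda$. From $\int\Div(F(|W|)W)=0$ we get
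\[
\int F(|W|)(\Delta\psi+h)\leq\int_{A_j}h+C\lambda\int_{A_j\setminus A_{j+1}}b\leq C(1+\lambda\beta_j)a_j.
\]
Since $|\Hess\psi|\leq(\Delta\psi+h)+4b\nu$, the right hand side also bounds the integral of $|\nabla|W||$ over $A_{j+1}\setminus A_{j+2}$. For $j\geq j_0(B)$ we have $|A_j|\leq|\Sigma|/2$, so the coarea formula and Lemma \ref{lem:iso} yield
\[
a_{j+2}\leq C(2^{-j}+\beta_j)\,a_j.
\]
As $\sum_j(2^{-j}+\beta_j)^2\leq C$, the arithmetic-geometric mean inequality gives $a_{j_0+2m}\leq C(C/m)^{m/2}$. This decays faster than any exponential.
\end{proof}

\subsection{The horizontal curve, the conformal factor and the shift}
For the rest of this section we assume in addition that $N\leq B$ and $t_*<\infty$. Constants may now depend on $\Sigma_0$.

In positive genus, \cite[Lemma 2.2]{BR} provides diffeomorphisms, generated by a vector field $X$, after pulling back by which
\begin{equation}\label{split}
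g=e^{2u}g_0,\qquad\pt g=2Nk-L_Xg.
\end{equation}
Here $g_0$ is hyperbolic, or flat of unit area, and the curve $g_0(t)$ is \emph{horizontal}, meaning that $\pt g_0$ is trace-free and divergence-free. On the sphere we take for $g_0$ the fixed round metric of $S^2\subset\R^3$ and, as in \cite{St}, fix the M\"obius freedom by $\int x\,d\mu_g=0$. In all cases we choose $X$ orthogonal to the Killing fields of $g_0$. The trace-free part of \eqref{split} is the $L^2(g_0)$-orthogonal decomposition
\begin{equation}\label{tf}
2Ne^{-2u}\ko=\pt g_0+(L_Xg_0)^\circ.
\end{equation}

\begin{lemma}\label{lem:split}
We have $u\geq-C$, and $g_0(t)$ converges smoothly to a metric as $t\to t_*$. Every causal curve $x(t)$ satisfies
\begin{equation}\label{speed}
|\dot x|_{g_0}\leq C\sqrt{\log\big(2+\norm\rho_{L^2(\Sigma_t)}+\norm{\nabla H}_{L^2(\Sigma_t)}\big)}.
\end{equation}
\end{lemma}
\begin{proof}
In positive genus, every non-trivial free homotopy class has extremal length at least $\mathrm{systole}^2/\mathrm{area}\geq c$. A short geodesic of $g_0$ has a collar of large modulus, so the injectivity radius of $g_0$ is bounded below. Elliptic estimates for $g_0$ are therefore uniform.

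Let $\bar u$ be the $g_0$-mean of $u$. The Gauss equation $-\Delta_{g_0}u=Ke^{2u}-K_{g_0}$ and \eqref{energy} bound $u-\bar u$ in $W^{1,1}$. By Fubini's theorem, any band of parallel loops of definite width contains a loop on which $|u-\bar u|\leq C$, and thus a loop of $g$-length at most $Ce^{\bar u}$. In positive genus we take the band around a shortest closed $g_0$-geodesic, and the systole bound gives $\bar u\geq-C$. On the sphere we choose six such loops bounding caps $\{\pm x_i>a_i^\pm\}$ with $a_i^\pm\in[\frac14,\frac12]$. These caps cover $S^2$, and by the normalisation each has at most $\frac45$ of the area. One of them has at least $\frac16$ of the area, so $\bar u\geq-C$ by Lemma \ref{lem:iso}. Now $u_-=\max(-u,0)$ is bounded in $L^1$ and satisfies $\Delta_{g_0}u_-\geq-C$. Hence $u\geq-C$.

It follows that the $L^q(g_0)$-norm of the left hand side of \eqref{tf} is at most $C\norm k_{L^q(g)}$. When the injectivity radius is bounded below, the horizontal projection is bounded from $L^1$ to every $C^m$ \cite[Corollary 3.2]{BR}. So $\pt g_0$ is bounded in every $C^m$, and $g_0(t)$ converges.

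Let $X^\perp$ be the part of $X$ orthogonal to the conformal Killing fields. Ellipticity of \eqref{tf} gives $\norm{X^\perp}_{W^{1,q}}\leq C\norm k_{L^q(g)}$ for $q=2,4$. By \eqref{energy} and the Brezis--Wainger inequality \cite{BW},
\[
\norm{X^\perp}_{L^\infty}\leq C\sqrt{\log(2+\norm k_{L^4(g)})}.
\]
In positive genus $X=X^\perp$. On the sphere $X=X^\perp+\nabla(b\cdot x)$ with $b\in\R^3$. Differentiating the normalisation shows that $\int dx(X)\,d\mu_g$ is bounded, and since $d\mu_g\geq c\,d\mu_{g_0}$ we get $|b|\leq C(1+\norm{X^\perp}_{L^\infty})$.

Finally, the Bochner identity $\int|\nabla\ko|^2+2K|\ko|^2=2\int|\Div\ko|^2$ and \eqref{constr} give
\[
\norm k_{L^4}^4\leq C(1+\norm\rho_{L^2}^2+\norm{\nabla H}_{L^2}^2).
\]
As $|\dot x|_{g_0}\leq|X|_{g_0}+Ne^{-u}$, this proves \eqref{speed}.
\end{proof}

\subsection{Subcritical discs of definite size}
\begin{lemma}\label{lem:discs}
There is $r_1>0$ such that, for all $t$, every closed $g_0$-ball of radius $r_1$ in $\Sigma_t$ lies in the interior of a subcritical disc.
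\end{lemma}
\begin{proof}
Fix a small $r_2$. For concentric $g_0$-balls $B_r$, the Cauchy--Schwarz inequality and \eqref{energy} give
\[
\int_0^{r_2}\Big(\oint_{\partial B_r}(1+|k|)\,ds_g\Big)^2\frac{dr}r\leq C.
\]
Given $\eps>0$, we thus find $r\in(r_1(\eps),r_2)$ such that $D=B_r$ satisfies $\oint_{\partial D}(1+|k|)\leq\eps$. Since $u\geq-C$, the complement of $D$ has definite area. So $|D|\leq C\eps^2$ by Lemma \ref{lem:iso}.

Let $A(s)$ be the area of the $s$-neighbourhood of $D$ in $(\Sigma_t,g)$, and let $L=A'$. The isoperimetric inequality gives $L(s)\geq2\theta s$ for almost all small $s$, with a uniform $\theta\in(0,1)$. If we had $\int_DK>2\pi-\theta$, the Fiala--Hartman inequality \cite{Har} and $K\geq-C$ would give
\[
L(s)\leq\eps+\int_0^s(\theta+CA),\qquad\text{hence}\qquad L(s)\leq\eps+\theta s+Cs(\eps+s)^2.
\]
For small $\eps$ and $s$ near $\sqrt\eps$ this is a contradiction. Along $\partial D$, a parallel null direction turns at rate at most $|k|$ relative to a $g$-parallel frame. Therefore
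\[
\hol(\partial D)-\id\leq\int_DK+\oint_{\partial D}|k|\leq2\pi-\theta+\eps<2\pi.
\]

For the second condition in \eqref{sub}, let $w^2$ be a positive first Dirichlet eigenfunction of a slightly larger disc. Its eigenvalue is at least $c\eps^{-2}$ by Cheeger's inequality. For small $\eps$ we thus have $\Delta w+|H||\nabla w|\leq-w$ on $D$. Given $x\in\DD\setminus D$, the function $\psi=\tau(\cdot,x)^2$ vanishes on $\partial D$. At a maximum point of $\psi/w$ on $D$, \eqref{hess} gives $\psi\leq4+2|H|\sqrt\psi$. This bounds $\psi/w$ independently of $x$.
\end{proof}

\section{Regularity above a subcritical disc}\label{sec:disc}
The goal of this section is the following result.

\begin{prop}\label{prop:disc}
Let $D\subset\Sigma$ be subcritical and $A\subset\inter D$ compact. Then $\{x\in J^+(\Sigma):J^-(x)\cap\Sigma\subset A\}$ is relatively compact in $M$.
\end{prop}

Here constants may depend on $D$ and on the solution near $D$. Put $\kappa=\frac1{20}$. We identify $D$ with the closed unit disc, preserving orientation, so that $A\subset\{|z|\leq\kappa/2\}$. Let $\omega_1,\omega_2,\omega_3$ be unit vectors in $\R^2$ with sum zero.

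\subsection{Optical coordinates}
A function $a\in C^\infty(D)$ is \emph{of type $i$} if its Euclidean gradient satisfies $|\nabla a-\omega_i|\leq\frac14$. We define
\[
v_a(x)=\max\{a(z):z\in J^-(x)\cap\Sigma\},\qquad x\in\DD.
\]
This function is non-decreasing along future causal curves. Near $D$ it agrees with the smooth solution $\hat v$ of the eikonal equation which equals $a$ on $D$ and increases to the future. An \emph{$a$-ray} is a null geodesic which starts at a \emph{foot} $z\in D$ with velocity $L=-\nabla\hat v$ and along which $v_a$ is constant.

Every $x\in\DD$ is reached by an $a$-ray. Indeed, a maximiser $z$ cannot lie in $I^-(x)$, as $da\neq0$. So it is joined to $x$ by a null geodesic. Along this geodesic $v_a$ is constant, which forces its initial velocity to be parallel to $\nabla\hat v$. Note that rays to $x$ lie in $J^-(x)\setminus I^-(x)$.

Apply Lemma \ref{lem:var} to an $a$-ray from $z$ to $x$, with displacements $b-C|b|^3n$ at $z$ and $b$ at $x$. For large $C$ the varied curve is timelike, so
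\begin{equation}\label{vsupp}
v_a(\exp_xb)\geq\hat v(\exp_zb)-O(|b|^3).
\end{equation}
Thus $v_a$ is locally semiconvex, and its generalised gradient at $x$ is the convex hull of the covectors $-\sca{L,\cdot}$ of the $a$-rays to $x$. In particular, $v_a$ increases strictly along timelike curves.

\begin{lemma}\label{lem:rays}
Transporting a fixed Euclidean norm from $D$ along the rays to $x$, of all types, gives uniformly equivalent norms on $T_xM$; we denote one of them by $|\cdot|$. If $a_i$ is of type $i$ and $L_i$ is the velocity at $x$ of an $a_i$-ray, then
\begin{equation}\label{gram}
c\leq-\sca{L_i,L_j}\leq C\qquad(i\neq j),
\end{equation}
and the basis $(L_1,L_2,L_3)$ has a fixed orientation. Along geodesics, $(v_{a_i}\circ\gamma)''\geq-C|\gamma'|^2$. The constants depend on the $a_i$ but not on $x$.
\end{lemma}
\begin{proof}
Let $x\notin D$, and consider an $a_i$-ray and an $a_j$-ray to $x$, $i\neq j$, with feet $z_i,z_j$. The covectors $da_i$ and $da_j$ are nowhere positive multiples of each other, so $v_{a_i}$ initially increases along the second ray. Hence $a_i(z_i)>a_i(z_j)$. The two rays meet only at $x$, since otherwise a broken null geodesic would put a foot into $I^-(x)$.

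Extend the rays within $D$ by the half-lines $z_i+s\omega_i$ and $z_j+s'\omega_j$. Apart from the feet these avoid $J^-(x)$, because $a_i$ and $a_j$ increase along them. They are also disjoint, since $z_i-z_j=s'\omega_j-s\omega_i$ would imply
\begin{equation}\label{disj}
0<a_i(z_i)-a_i(z_j)\leq-\tfrac12(s+s')+\tfrac14(s+s').
\end{equation}
The two extended rays therefore form a chord of $\partial D$. Corollary \ref{cor:chord} gives the equivalence of the norms and the upper bound in \eqref{gram}. Two rays of the same type are compared through one of another type. Three extended rays project to arcs which meet only at $\pi(x)$. Their cyclic order at $\pi(x)$ is thus that of $\omega_1,\omega_2,\omega_3$, which fixes the orientation.

The rays have bounded affine length. To see this, let $q=\exp_z(-\delta n)$, where $z$ is the foot. Along the ray, $\tau(q,\cdot)^2$ is convex, has initial slope at least $c$, and is bounded by \eqref{sub}.

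Finally, $\Hess\hat v$ is bounded and has $L$ in its kernel. So \eqref{vsupp} gives
\[
(v_{a_j}\circ\gamma)''\geq-C\operatorname{dist}(\gamma',\R L_j)^2
\]
along geodesics. If $\gamma$ is an $a_i$-ray, the squared distance is at most $-C\sca{L_i,L_j}$, because both vectors are null and of size comparable to one. Then $y=v_{a_j}\circ\gamma$ satisfies $y''\geq-Cy'$ and $y'(0)\geq c$. This gives the lower bound in \eqref{gram}.
\end{proof}

Now take $a_i=\omega_i\cdot z+\kappa|z|^2$ and write
\[
v_{a_i}=v_i=\bar v+\omega_i\cdot y,\qquad(\bar v,y)\in\R\times\R^2.
\]
On $D$ we have $(\bar v,y)=(\kappa|z|^2,z)$. By Lemma \ref{lem:rays} and multilinearity, all generalised Jacobians of $(v_1,v_2,v_3)$ are uniformly invertible. By Clarke's inverse function theorem \cite{Cl}, $(\bar v,y)$ is a local homeomorphism, and it changes $|\cdot|$-lengths by a bounded factor. Along a future causal curve all $v_i$ are non-decreasing, so
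\begin{equation}\label{cone}
|y'|\leq2\bar v',\qquad c|\gamma'|\leq\bar v'\leq C|\gamma'|.
\end{equation}

For $0\leq l<\kappa$ let $\Omega_l=\{\bar v\leq l\}\subset\DD$ and $S_l=\{\bar v=l\}$. The set in Proposition \ref{prop:disc} lies in some $\Omega_l$, so it suffices to prove that all $\Omega_l$ are compact. Each $\Omega_l$ is connected, as we see by moving to the past until we reach $D$, and $\Omega_0$ is a point. If $\Omega_l$ is compact, then so is $\Omega_{l'}$ for slightly larger $l'$, because $\bar v>l$ on the boundary of a compact neighbourhood. We may thus fix $l_*\in(0,\kappa)$, assume that $\Omega_l$ is compact for $l<l_*$, and must show that $\Omega=\{\bar v<l_*\}$ is relatively compact in $M$. Its closure is then $\Omega_{l_*}$.

By \eqref{cone}, $(\bar v,y)$ maps $\Omega$ into the convex set $\PP=\{\kappa|y|^2\leq\bar v<l_*\}$, and only points of $D$ are sent to the paraboloid. The map is proper, so it is a covering, and it has one sheet near the paraboloid. We use it to identify $\Omega$ with $\PP$. Near the edge $\kappa|y|^2=l_*$ the coordinates are smooth and $\Omega$ is relatively compact. It remains to study the \emph{top points} $o=(l_*,y)$ with $\kappa|y|^2<l_*$.

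\subsection{Non-concentration of energy}
\begin{lemma}\label{lem:hor}
Transport along coordinate segments in $S_l$ parallel to some $\omega_i$ is bounded, uniformly in $l<l_*$.
\end{lemma}
\begin{proof}
From $x\in S_l$ follow the direction $-\omega_i$ to $D$, and continue in that direction within $D$ to $\partial D$. After its initial point, this path has $\bar v\geq l$ and $v_i<v_i(x)$, and it avoids $I^-(x)$. On an extended $a_i$-ray to $x$ we have $v_i\geq v_i(x)$, so no point of it lies in the chronological past of the path. The two arcs therefore form a chord of $\partial D$, and Corollary \ref{cor:chord} applies.
\end{proof}

The surface $\hat S_l=S_l\cup(D\setminus\Omega_l)$ is an achronal Lipschitz disc parametrised by $|y|\leq1$. Transporting a fixed orthonormal frame from $\partial D$ along its lines in direction $\omega_1$ defines a locally Lipschitz frame $e$ on $\Omega$. It is bounded by the lemma.

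\begin{lemma}\label{lem:flux}
For every $\eps>0$ there is $\delta>0$ such that, for every $l<l_*$ and every parallelogram $Q\subset S_l$ with sides parallel to $\omega_1,\omega_2$ and diameter at most $\delta$, the transport around $\partial Q$ is $\eps$-close to the identity.
\end{lemma}
\begin{proof}
Sweep out $\hat S_l$ by the lines parallel to $\omega_1$. The holonomy $h_\sigma$ around the swept region increases from $\id$ to $\hol(\partial D)$, so it stays in a compact set. Its logarithmic derivative $Z_\sigma$ lies in $\mathcal C$, and
\[
\frac d{d\sigma}\int_0^{2\pi}h_\sigma\,d\alpha=\int_0^{2\pi}Z_\sigma\circ h_\sigma\,d\alpha\geq c|Z_\sigma|.
\]
Thus $\int|Z_\sigma|\,d\sigma\leq C$. On $\mathcal C$ the norm is comparable to a linear function, so there is no cancellation in \eqref{stokes}. With Lemma \ref{lem:hor} we get $\int_{S_l}|R(\partial_{y_1},\partial_{y_2})|\,dy\leq C$.

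By \eqref{EV}, $|R(\partial_{y_1},\partial_{y_2})|$ is comparable to
\[
\int|p|\,f\,|\sca{p,\partial_{y_1}\times\partial_{y_2}}|\,d\mathrm{vol}(p).
\]
Without the factor $|p|$ this is the particle flux, which by Liouville's theorem is induced by a fixed measure $m$ on the worldlines. Every worldline starting in $\Omega$ crosses $S_l$ for $l$ close to $l_*$, since $\Omega_l$ is compact. Along it, Lemma \ref{lem:rays} and \eqref{cone} give $\bar v''\geq-C(\bar v')^2$. So $e^{C\bar v}\bar v'$ is non-decreasing and comparable to $|p|$. Let $E$ be the supremum of $|p|$ along the part of a worldline in $\Omega$. Letting $l\to l_*$, monotone convergence gives $\int E\,dm<\infty$. As $f$ is bounded, we have for every $\Lambda$
\[
\int_Q|R(\partial_{y_1},\partial_{y_2})|\,dy\leq C\int_{E>\Lambda}E\,dm+C\Lambda^3\delta^2.
\]
We choose first $\Lambda$ and then $\delta$, and conclude by \eqref{stokes} and Lemma \ref{lem:hor}.
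\end{proof}

The functions $v_i$ may have creases at a top point. After a small change of the data, however, the metric becomes continuous there.

\begin{lemma}\label{lem:cont}
For every top point $o$ there are $\tilde a_i$ of type $i$ such that the products $\sca{\tilde L_i,\tilde L_j}$ of the velocities of $\tilde a_i$-rays to $x$ converge as $x\to o$.
\end{lemma}
\begin{proof}
Take a sequence $x_m\to o$ such that the feet of $a_i$-rays to $x_m$ converge to points $z_i$. Then $a_i(z_i)=v_i(o)$. By \eqref{cone} we have $\bar v(z_i)<l_*$, since $o$ is not on the paraboloid. The limit geodesic $\gamma_i$ from $z_i$ is an $a_i$-ray up to every level $l<l_*$.

Put $\tilde a_i=a_i-\frac1{40}|z-z_i|^2$ and $\tilde v_i=v_{\tilde a_i}\leq v_i$. By Lemma \ref{lem:rays}, $\tilde v_i$ is Lipschitz on $\PP$, and the sequence $x_m$ shows that $\tilde v_i(o)=v_i(o)$. The foot $z$ of an $\tilde a_i$-ray to $x$ satisfies
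\[
\tfrac1{40}|z-z_i|^2\leq v_i(x)-\tilde v_i(x).
\]
So these rays converge to $\gamma_i$ on each $\Omega_l$ as $x\to o$.

Fix $\eps>0$. For $l$ close to $l_*$, \eqref{cone} and Lemma \ref{lem:flux} provide a parallelogram $Q\subset S_l$ with $\eps$-small holonomy whose interior contains $J^-(x)\cap S_l$ for all $x$ near $o$. Let $\gamma_i$ cross $S_l$ at $q_i$, and let an $\tilde a_i$-ray to $x$ cross it at $q_i(x)$. Continue from $q_i(x)$ within $S_l$ in direction $\omega_i$ to $\partial Q$.

We claim that these segments avoid $I^-(x)$ when $x$ is close to $o$. Since $q_i$ is an interior point of $\gamma_i$, this is the only $a_i$-ray and the only $\tilde a_i$-ray to $q_i$. Hence $v_i-\tilde v_i$ has small Lipschitz constant near $q_i$. So $\tilde v_i$ increases from the value $\tilde v_i(x)$ along an initial piece of the segment, of fixed length $s_0$. Beyond that piece, $v_i\geq\tilde v_i(x)+s_0>v_i(x)$. This proves the claim. The three segments are also disjoint for $x$ close to $o$, by the computation \eqref{disj}, because $v_i(q_i)=v_i(o)>v_i(q_j)$ by \eqref{gram}.

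Any two of the rays above $S_l$, together with their segments, thus form a chord of $\partial Q$. By \eqref{chord} and Lemma \ref{lem:hor}, the transport from $q_i(x)$ to $q_j(x)$ through $x$ differs by $O(\eps)$ from the transport along the segments and $\partial Q$. The latter converges as $x\to o$, and so do the velocities at $q_i(x)$ and $q_j(x)$. The limiting oscillation of $\sca{\tilde L_i,\tilde L_j}$ is therefore $O(\eps)$, and $\eps$ was arbitrary.
\end{proof}

\subsection{Bounds on the momenta}
\begin{lemma}\label{lem:mom}
The momenta $|p|$ are bounded on the support of $f$ over $\Omega$, and $|\Rm|+|\nabla e|\leq C$ on $\Omega$.
\end{lemma}
\begin{proof}
\textbf{Almost Minkowskian coordinates.} Fix a top point $o$ and a small $\eps>0$. Constants will not depend on $\eps$. On a small coordinate ball $U$ about $o$ in $\Omega$, put
\[
\tilde v=\textstyle\sum_i\tilde v_i,\qquad w_i=\tilde v_i+C(\tilde v-\inf_U\tilde v)^2.
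\]
By Lemma \ref{lem:rays}, each $w_i$ is convex along causal geodesics if $C$ is large and $U$ is small. By Lemma \ref{lem:cont}, after shrinking $U$ there is a fixed linear image $Z:U\to\R^{2,1}$ of $(w_1,w_2,w_3)$, with $Z^0$ a positive multiple of $\sum w_i$, such that
\begin{equation}\label{mink}
|\sca{Z',Z'}-\sca{\gamma',\gamma'}|\leq\eps|Z'|^2
\end{equation}
along Lipschitz curves $\gamma$. As before, $Z$ is a local bi-Lipschitz homeomorphism. Along future causal curves, $(Z^0)'$, $|Z'|$, $\bar v'$ and $|\gamma'|$ are comparable. The reverse triangle inequality for a slightly widened Minkowski metric shows that, for $x'\in J^+(x)$ near $o$ and $d=Z(x')-Z(x)$,
\begin{equation}\label{upper}
\tau(x,x')^2\leq-\sca{d,d}+C\eps(d^0)^2.
\end{equation}

\textbf{Growth over one scale.} Let $\gamma$ be a worldline with $x=\gamma(0)$ near $o$. Let $P$ be the right derivative of $Z\circ\gamma$ at $0$, and suppose that $P^0\geq\eps^{-1/2}$. Then $|\sca{P,P}|\leq C\eps(P^0)^2$ by \eqref{mink}.

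Put $r=c(l_*-\bar v(x))$ with $c$ small. The segment from $Z(x)$ to $Z(x)+(r,0,0)$ lifts to a timelike curve in $U$ from $x$ to a point $x'$. So $\psi=\tau(\cdot,x')^2$ satisfies $\psi(x)\geq(1-C\eps)r^2$. For a small $\delta$, let $d_\pm=Z(\gamma(\pm h))-Z(x)$, where $h$ is chosen so that $d_+^0=\delta r$. Put $q=d_+^0+d_-^0$. By convexity, $|d_-^0|\leq hP^0\leq\delta r$ and $0\leq q\leq\delta r$. Moreover, the $w_i$-components of $d_\pm\mp hP$ are non-negative, so $|d_\pm\mp hP|\leq Cq$. It follows that
\[
|\sca{d_\pm,d_\pm}|\leq C\eps r^2+C\delta rq.
\]
Now $\psi$ is convex along $\gamma$, so \eqref{upper} gives
\[
2(1-C\eps)r^2\leq\psi(\gamma(h))+\psi(\gamma(-h))\leq2r^2-2rq+C\eps r^2+C\delta rq.
\]
We fix $\delta$ so small that the last term is absorbed, and obtain $q\leq C\eps r$. Then $hP^0\geq\delta r-q\geq\delta r/2$. By convexity, the slope of $Z^0\circ\gamma$ at $h/2$ is at most
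\[
P^0+2q/h\leq(1+C\eps)P^0.
\]
By that time $Z^0$ has grown by at least $\delta r/4$, so $l_*-\bar v$ has decreased by a definite factor.

\textbf{Iteration.} Near $o$, the momentum thus grows at most like $(l_*-\bar v)^{-C\eps}$. We choose $\eps$ with $C\eps\leq\frac16$. Finitely many such neighbourhoods, together with a neighbourhood of the edge, cover the top of $\PP$. By \eqref{cone}, each worldline stays in one of them above a fixed level $l<l_*$, and below that level the momenta are bounded by compactness. Hence $|p|\leq C(l_*-\bar v)^{-1/6}$ on the support of $f$.

As $f$ is bounded, this gives $|\Rm|\leq C(l_*-\bar v)^{-1/2}$. By \eqref{stokes}, applied to the lines defining $e$, the same bound holds for $|\nabla e|$. It is integrable in $\bar v$, so the geodesic equation in the frame $e$ shows that $|p|$ is bounded. Then so are $\Rm$ and $\nabla e$.
\end{proof}

\subsection{Higher regularity and extension}
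\begin{proof}[Proof of Proposition \ref{prop:disc}]
On the orthonormal frame bundle, the geodesic flow is generated by one of the fields of the canonical parallelism. The structure functions of this parallelism are constants and components of $\Rm$. Worldlines in $\Omega$ have bounded length, and parallel frames along them stay bounded. So if $\nabla^i\Rm$ is bounded for $i\leq j$, the variational equations bound $j+1$ derivatives of the flow, and hence of $f$. By \eqref{EV} and Lemma \ref{lem:mom}, $\nabla^{j+1}\Rm$ is then bounded. By induction, all derivatives of $\Rm$ and $f$ are bounded on $\Omega$.

Let $x\in\Omega$ be close to a top point $o$. By \eqref{gram} the gradients of $\bar v$ are uniformly timelike. So there is $\theta<1$ such that $\bar v$ decreases in all directions $w=(w^0,\vec w)$ with $w^0\leq-\theta|\vec w|$ in the frame $e$. Fix $\theta'\in(\theta,1)$. As $\nabla e$ is bounded, for small $r$ the map $\exp_x$ is defined on the cone $\{-2r\leq w^0\leq-\theta'|\vec w|\}$ and takes values in $\Omega$. The pulled-back solution, rescaled to unit size, converges smoothly to Minkowski space with $f=0$ as $r\to0$, uniformly in $x$.

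We claim that the image $\Delta$ of the section $w^0=-r$ is embedded and acausal. The coframe of $e$ has bounded exterior derivative. On the convex set $\PP\cap B_{Cr}(x)$, the Poincar\'e homotopy operator \cite{IL} therefore gives a Lipschitz map $Y$ to $\R^{2,1}$ whose differential is $O(r)$-close to this coframe. For $w,w'$ in the section,
\[
Y(\exp_xw)-Y(\exp_xw')=w-w'+O(r|w-w'|).
\]
This is uniformly spacelike, whereas the increment of $Y$ along a causal curve is almost causal. This proves the claim.

The section has radius $r/\theta'>r$, so its Minkowskian domain of dependence contains a neighbourhood of the vertex. Fix $r$ small. By (F1), $x$ has a relatively compact neighbourhood in $M$ which is close to a Minkowski ball of radius $cr$, with $e(x)$ close to the standard frame. Since $\nabla e$ is bounded, it contains a coordinate ball in $\Omega$ about $x$ whose radius is independent of $x$. Taking $x$ close enough to $o$, we see that a neighbourhood of $o$ in $\Omega$ is relatively compact in $M$. As $\overline\PP$ is compact, $\Omega$ is relatively compact.
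\end{proof}

\section{Lifespan estimate and proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Proposition \ref{prop:life}]
Move $\Sigma_0=\Sigma$ with speed $N=H+B+1$, using (F2). Then $\pt N=\Delta N-VN$, so $0<N\leq2B+1$. Section \ref{sec:split} thus applies, with a larger $B$, as long as the flow exists and $t\leq1$.

The function $w=\log((2B+1)/N)\geq0$ is initially bounded. By \eqref{energy} it satisfies $\frac d{dt}\int w+\int|\nabla w|^2\leq C+C\int w$. Hence
\begin{equation}\label{w}
\sup_t\int w\,d\mu+\iint\big(|\nabla w|^2+|\nabla H|^2\big)\,d\mu\,dt\leq C(B).
\end{equation}
Let $t<t'$, and let $\sigma=\int_t^{t'}N$ be the proper time along normal lines. For at least half of the times in $[t,t']$ we have $\norm{\nabla w}_{L^2}^2\leq C/(t'-t)$. At these times Trudinger's inequality bounds $\int N^{-q}$, and Jensen's inequality then gives
\begin{equation}\label{sigma}
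\int\sigma^{-q}\,d\mu\leq\exp\big(C(B,q)/(t'-t)\big)\qquad\text{for }1\leq q<\infty.
\end{equation}

Suppose that the flow has maximal time $t_*\leq1$. For $t\geq t_*/2$ let $t'=(t+t_*)/2$ and $\psi=\tau(\cdot,\Sigma_{t'})^2$. Along a worldline, $\psi$ is convex and bounded. Each particle has spent a definite proper time between $\Sigma_0$ and $\Sigma_t$, because the initial support of $f$ is compact. So \eqref{supp} gives $-\sca{p,\xi}\leq C$ on the support of $f$ over $\Sigma_t$. On the other hand, $-\sca{p,\xi}\geq|\sca{p,n}|\,\psi/(2\xi^0)$ and $\psi\geq\sigma^2$. Since $f$ is bounded, \eqref{hess}, Lemma \ref{lem:grad} and \eqref{sigma} yield
\begin{equation}\label{rho}
\rho\leq C\Big(\frac{1+|\nabla\psi|}{\sigma^2}\Big)^3\quad\text{a.e.},\qquad\text{hence}\qquad\log\big(2+\norm\rho_{L^2(\Sigma_t)}\big)\leq\frac C{t_*-t}.
\end{equation}
By \eqref{speed}, causal curves have $g_0$-speed at most $C(t_*-t)^{-1/2}+C\norm{\nabla H}_{L^2}$. This is integrable in time by \eqref{w}.

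We can therefore choose $t_1<t_*$ such that, for every $x$ on a later slice, $J^-(x)\cap\Sigma_{t_1}$ has $g_0$-diameter less than $r_1/2$. Each of these sets lies in one of finitely many closed balls of radius $r_1$. By Lemma \ref{lem:discs} and Proposition \ref{prop:disc}, the flow stays in a compact set. This contradicts (F2), so the flow exists on $[0,1]$.

Finally, consider $\varphi=\tau(\Sigma_0,\cdot)^2$ on $\Sigma_1$. By \eqref{sigma} and Lemma \ref{lem:grad}, $1/\varphi$ and $\nabla\varphi$ are bounded in every $L^q$ in terms of $B$ alone. Thus $\log\varphi$ is bounded in $W^{1,4}$, and hence in $L^\infty$ by Lemma \ref{lem:iso}. So $\tau(\Sigma_0,\cdot)>\eta(B)>0$ on $\Sigma_1$, and the closed set in the proposition lies between $\Sigma_0$ and $\Sigma_1$.
\end{proof}

\begin{cor}\label{cor:cpt}
Every family of slices satisfying \eqref{fam} for some $B$ stays in a compact subset of $M$.
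\end{cor}
\begin{proof}
By Lemma \ref{lem:iso} the slices satisfy \eqref{B} with a uniform constant. For $t_1$ close to $t_*$ and $t>t_1$, we have $\tau(\Sigma_{t_1},\Sigma_t)\leq\int_{t_1}^{t_*}\sup N\leq\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crush}]
Let $\Sigma'$ be a slice. By Lemma \ref{lem:complete}, $\tau(\Sigma',\cdot)$ is bounded. On $I^+(\Sigma')$ it is locally Lipschitz, with unit timelike gradient almost everywhere. The gradient of $2\tau(\Sigma',\cdot)$ thus lies in the interior of the convex set of past timelike vectors of length at least one. Mollifying on a locally finite cover, we obtain a smooth \emph{bounded} function $\Phi$ on $I^+(\Sigma')$ with $d\Phi(n)\geq1$ for all future unit vectors $n$.

Take a slice in $I^+(\Sigma')$ and move it with speed $N=H-\Phi+\Lambda$, where $\Lambda$ is so large that $N>0$ initially. Then
\[
\pt N=\Delta N-(V+d\Phi(n))N,\qquad\text{so}\qquad0<N\leq Ce^{-t}.
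\]
Hence \eqref{fam} holds. By Corollary \ref{cor:cpt} and (F2), the flow exists for all time. Eventually $H\leq1+\sup\Phi-\Lambda$, and $\Lambda$ can be taken arbitrarily large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that both the future and the past are complete. Fix a slice $\Sigma$ and choose points with $\tau(z_m,\Sigma)\to\infty$ and $\tau(\Sigma,y_m)\to\infty$. By the proof of Lemma \ref{lem:complete}, the maximisers from $z_m$ to $y_m$ cross $\Sigma$ with bounded unit tangent, and their lengths tend to infinity on both sides. They subconverge to a complete timelike line. So $M$ is a product by (F4), its slices have $V\equiv0$, and we are in case (a).

Otherwise, by Theorem \ref{thm:crush} we may assume that the past is crushing. Then $V\not\equiv0$ on every slice. By (F3) there is a CMC slice with $H>0$. It belongs to a maximal CMC foliation with $H\in(H_-,H_+)$, whose leaves leave every compact set as $H$ approaches a finite endpoint. The maximum principle gives $0<N\leq2/H^2$ for $H\neq0$. So Corollary \ref{cor:cpt} excludes finite non-zero endpoints. Thus $H_+=\infty$ and $H_-\in\{0,-\infty\}$. By (F4), timelike curves in the past of a leaf with $H>0$ have length at most $2/H$, so the leaves cover the past.

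If the future is crushing, then by (F3) the leaves with $H>0$ lie in the past of a fixed slice with $H<0$. Hence $H_-=-\infty$, and the leaves cover the future by (F4). On the maximal leaf, \eqref{constr} and $V\not\equiv0$ give $\int K>0$. So it is a sphere, and we are in case (c).

If the future is complete, then $H_-=0$ by (F4). For a fixed leaf $\Sigma$, the sets $\{\tau(\Sigma,\cdot)\leq\ell\}\cap J^+(\Sigma)$ are compact, since they are covered by normal geodesics of length $\ell$. So there are points $y$ on the leaves with $\tau(\Sigma,y)$ arbitrarily large. By Lemma \ref{lem:complete}, every point of $M$ lies in the past of some leaf. The leaves therefore cover $M$, and we are in case (b).
\end{proof}

\end{document}
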